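# Heteroclinic Fatou components: non-unique limit sets and wandering domains over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quadratic endomorphism of $\mathbb P^2$ and a cubic polynomial map of $\mathbb C^2$, each with an invariant Fatou component whose limit set is not unique. This answers a question of Lyubich and Peters. The components are of a new type: their orbits circulate along a cycle of saddle points, and their limit sets include both the saddles and disjoint hyperbolic Riemann surfaces. The same mechanism gives explicit endomorphisms of $\mathbb P^2$ over $\mathbb Q$, and polynomial maps with integer coefficients, that have wandering Fatou components.

## 1. Introduction

Let $F$ be a holomorphic endomorphism of $\mathbb P^2$ of degree at least two, and let $\Omega$ be an invariant Fatou component. A *limit map* is a locally uniform limit $h=\lim F^{n_j}$ on $\Omega$, where $n_j\to\infty$. Its image is a *limit set*. The component is *recurrent* if some orbit in $\Omega$ accumulates in $\Omega$.

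### Previous results

Recurrent components were classified by Fornæss–Sibony [FS] and Ueda [U]. The best result for non-recurrent components is due to Lyubich and Peters [LP]. They proved that **if the limit set is independent of $h$**, then it is either a fixed point, or a disc, punctured disc or annulus on which $F$ is an irrational rotation. All these cases occur [BFP].

Whether the uniqueness hypothesis can fail is Question 30 of [LP]. It is described in [BFP] as the main difficulty of the non-recurrent case, and the hypothesis still appears in the recent account [B]. Astorg and Boc Thaler [AB] found a component that would answer the question if it were periodic, but they expect it to wander.

For transcendental Hénon maps, Beltrami, Benini and Saracco [BBS] constructed periodic components with two disjoint hyperbolic limit sets; see also [Be]. These limit sets lie on the line at infinity, where the map is undefined, and [BBS] suggest this as a possible reason for the phenomenon.

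Wandering components on $\mathbb P^2$ have been obtained by parabolic implosion [ABDPR, ABP, AB] and by unfolding homoclinic tangencies [BB]. The explicit examples have transcendental coefficients, and the parameters in [BB] come from an infinite selection process. I know of no earlier example defined over a number field.

### New results

Consider the quadratic *triangle family*
$$T_{a,b}[x:y:z]=[\,x(x+by+az):y(y+bz+ax):z(z+bx+ay)\,]$$
and the cubic polynomial *square family*
$$S_{a,b}(x,y)=\big(f(x,y),\,f(y,1-x)\big),\qquad f(x,y)=x+x(1-x)\,\ell(x,y),$$
where $\ell(x,y)=(a-1)(1-x-y)+(1-b)(x-y)$.

The first preserves the $q=3$ lines $xyz=0$. The second preserves the $q=4$ lines $xy(1-x)(1-y)=0$. Label the lines $L_\nu$ and the vertices $p_\nu$, for $\nu\in\mathbb Z/q$, so that $L_\nu$ joins $p_\nu$ to $p_{\nu+1}$ (see §2). Each vertex is fixed, with eigenvalues $a$ and $b$.

**Theorem A.** *In each family there are parameters $(a,b)$, arbitrarily close to $(1,1)$ and with $|b|<1<|a|$, for which the map $F$ is a holomorphic endomorphism of $\mathbb P^2$ with an invariant non-recurrent Fatou component $\Omega$ such that:*

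1. *The constant limit maps are exactly the $q$ vertices.*
2. *Every other limit map has rank one and takes values in some $L_\nu$, and every $\nu$ occurs. Its image is a hyperbolic domain in $L_\nu$ that meets none of the other lines. All points of this image converge to $p_{\nu+1}$ under iteration.*
3. *For every $z\in\Omega$, the measures $\frac1n\sum_{j<n}\delta_{F^j(z)}$ do not converge.*

Thus $\Omega$ has at least $2q$ pairwise disjoint limit sets, of two different dimensions. This answers the question of Lyubich and Peters for both $\mathbb P^2$ and $\mathbb C^2$, and their list is incomplete without its hypothesis already in degree two. The corresponding question for polynomial Hénon maps is not settled here.

**Theorem B.**

1. *Let $P(x,y,z)=x^2-N^{-2}y^2+Nz^2-\frac15yz$. For every sufficiently large integer $N$, the map*
$$[x:y:z]\mapsto[\,xP(x,y,z):yP(y,z,x):zP(z,x,y)\,]$$
*is a holomorphic endomorphism of $\mathbb P^2$ with a wandering Fatou component.*
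2. *There is a polynomial map of $\mathbb C^2$ with integer coefficients that extends holomorphically to $\mathbb P^2$ and has a wandering Fatou component.*

The proof gives a further mechanism for wandering components, as asked for in [D, Question 3.2(1)].

### Method

Attracting heteroclinic cycles with divergent averages are classical in real dynamics: see Bowen's example [T], and [Z] for a real member of the triangle family. In those examples nearby orbits lose synchronization at the saddles, which prevents normality.

The new observation is that complex eigenvalues separate attraction from this loss of synchronization. The cycle attracts when $-\log|b|/\log|a|>1$. Differences in passage time are instead multiplied at each saddle by approximately $\rho=-\log b/\log a$, and we can arrange $|\rho|<1$ at the same time.

The use of a limiting return map follows [ABDPR], and a rotation domain of such a map is used in [ABP]. The use of Pisot numbers to make phases converge comes from [AB]. Section 5 is a standard KAM argument in the style of [CCL], which we prove in full.

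## 2. The return map of a cycle

In the triangle case put $\kappa=1$ and use coordinates $(x,y)$ in the affine chart $x+y+z=1$. In the square case put $\kappa=0$. The affine map
$$\sigma(x,y)=(1-y-\kappa x,\ x),\qquad \sigma^{-1}(x,y)=(y,\ 1-x-\kappa y)$$
has order $q$. Let $L_0=\{y=0\}$, $p_0=(0,0)$, $L_\nu=\sigma^\nu L_0$ and $p_\nu=\sigma^\nu p_0$.

In this section $F$ is any holomorphic endomorphism of $\mathbb P^2$ that commutes with $\sigma$ and preserves $L_0$. Then $F=(xA,yB)$ with $A,B$ rational. Put $a=A(0,0)$ and $b=B(0,0)$, and assume
$$|a|>1,\qquad 0<|ab|<1.$$
Let $g(x)=xA(x,0)$ be the map on $L_0$, and let $m(x)=B(x,0)$ be the transverse multiplier. The symmetry gives
$$g(1)=1,\qquad g'(1)=b,\qquad m(x)=A(0,1-x),\qquad m(0)=b,\qquad m(1)=a.$$

Let $\Psi$ be the Poincaré function of $g$ at $0$, so that $\Psi(0)=0$, $\Psi'(0)=1$ and $\Psi(a\xi)=g(\Psi(\xi))$. Write $x_j=x_j(\xi)=\Psi(a^j\xi)$ for $j\in\mathbb Z$.

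Let $\mathcal U$ be the open set of $\xi\ne0$ such that $x_j\to1$ as $j\to+\infty$, while $x_j\notin\{0,1,\infty\}$ and $m(x_j)\ne0$ for all $j$. On $\mathcal U$ define
$$\beta(\xi)=\lim_{j\to\infty}b^{-j}(1-x_j),\qquad \gamma(\xi)=\prod_{j<0}\frac{m(x_j)}b\ \prod_{j\ge0}\frac{m(x_j)}a. \tag{1}$$
Both converge geometrically, locally uniformly. They are zero-free and holomorphic in $\xi$ and in the coefficients of $F$. They satisfy
$$\beta(a\xi)=b\,\beta(\xi),\qquad \gamma(a\xi)=(a/b)\,\gamma(\xi). \tag{2}$$

Below, multiplying a pair by $1+O(\cdot)$ means multiplying each coordinate by its own such factor.

**Lemma 1.** *There are local coordinates $(X,Y)$ at $p_0$ in which*
$$F(X,Y)=(aX,bY)\,(1+O(XY)).$$

*Proof.* For a holomorphic germ $U$ with $U(0,0)=1$, put
$$U^*(x,y)=\prod_{j\ge0}U(F^j(0,y))\Big/\prod_{j\ge1}U(g^{-j}(x),0),$$
using the local inverse of $g$ at $0$. The function $U\cdot(U^*\circ F)/U^*$ equals $1$ on both axes, so it is $1+O(xy)$. Take $X=x\,(A/a)^*$ and $Y=y\,(B/b)^*$. ∎

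On $L_0$ we have $x=\Psi(X)$. Fix a small bidisc $\Delta=\{|X|,|Y|\le\delta\}$ on which the lemma holds, $|Y\circ F|\le|Y|$, and $|(XY)\circ F|\le|ab|^{1/2}|XY|$. Let $\chi_n(\xi,\eta)$ be the point with $(X,Y)=(\xi,a^{-n}\eta)$.

**Proposition 2.** *Let $l\in\mathbb Z$, and let $K\subset\mathcal U\times\mathbb C^*$ be a compact set on which $|\xi|<\delta$ and $|a^l\gamma(\xi)\eta|<\delta$. There is $J$ such that, for large $n$ and $J\le j\le n+l$, the point $\sigma^{-1}F^j\chi_n(\xi,\eta)$ lies in $\Delta$ and has coordinates*
$$(X,Y)=\big(a^{j-n}\gamma(\xi)\eta,\ b^j\beta(\xi)\big)\,\big(1+O(|a|^{-n})\big), \tag{3}$$
*uniformly in $j$ and on $K$. For each fixed $j\ge0$, $F^j\chi_n(\xi,\eta)\to(x_j,0)$ uniformly on $K$.*

*Proof.* The last assertion follows from continuity. Choose $J$ so that $(0,1-x_j)$ is interior to $\Delta$ for all $j\ge J$, throughout $K$. Write $\approx$ for equality up to a factor $1+O(|a|^{-n})$.

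By the definition of $Y$, the initial point has $y\approx a^{-n}\eta\prod_{j<0}(m(x_j)/b)$. The first $J$ iterates multiply $y$ by $\approx\prod_{0\le j<J}m(x_j)$. We then apply $\sigma^{-1}$, and arrive within $O(|a|^{-n})$ of $(0,1-x_J)$. At that point
$$X/x=\prod_{j\ge J}\frac{m(x_j)}a,\qquad Y=b^J\beta(\xi).$$
This proves (3) for $j=J$.

While the orbit stays in $\Delta$, the quantity $|XY|$ decreases geometrically from its initial size $O(|a|^{-n})$. So the product of all error factors from Lemma 1 is $1+O(|a|^{-n})$. For $j\le n+l$ we have $|a^{j-n}\gamma\eta|\le\max_K|a^l\gamma\eta|<\delta$. By induction, the orbit stays in $\Delta$ and (3) holds for all these $j$. ∎

Suppose now that $n_k\to\infty$ are integers with
$$\lambda_k:=a^{n_{k+1}}b^{n_k}\longrightarrow\lambda\in\mathbb C^*. \tag{4}$$
Define the *limiting return map*
$$\mathcal L(\xi,\eta)=\big(\gamma(\xi)\eta,\ \lambda\beta(\xi)\big).$$
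By (2), it commutes with $D(\xi,\eta)=(a\xi,b\eta)$. Proposition 2 gives, on $K$,
$$F^{n_k+l}\circ\chi_{n_k}=\sigma\circ\chi_{n_{k+1}}\circ R_{k,l},\qquad R_{k,l}=(D^l\circ\mathcal L)\big(1+O(|a|^{-n_k}+|\lambda_k-\lambda|)\big). \tag{5}$$

We will use two remarks.

- **Normalization.** Any compact $K\subset\mathcal U\times\mathbb C^*$ satisfies the hypotheses of Proposition 2, for finitely many prescribed $l$, after we apply a large power of $D^{-1}$.
- **Normality.** Let $k_0$ be large. Suppose an open set $W\subset K$ stays in $K$ under the successive maps $R_{k,l_k}$, $k\ge k_0$, where the $l_k$ are among these finitely many values. By Proposition 2, the iterates of $F$ on $\chi_{n_{k_0}}(W)$ stay in a bounded subset of $\mathbb C^2$. By Montel's theorem, $\chi_{n_{k_0}}(W)$ lies in the Fatou set.

## 3. Wandering components

**Proposition 3.** *If (4) holds and $\mathcal L$ has an attracting fixed point, then $F$ has a wandering Fatou component.*

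*Proof.* After normalization, Proposition 2 applies with $l=0$ near the fixed point $(\xi_*,\eta_*)$. Choose a small ball $W$ about it, in a norm for which $\mathcal L$ is a contraction. For a large multiple $k_0$ of $q$, the maps $R_{k,0}$ with $k\ge k_0$ send $W$ into itself, and their compositions converge to $(\xi_*,\eta_*)$. So $O=\chi_{n_{k_0}}(W)$ lies in the Fatou set, and a subsequence of iterates converges on $O$ to the constant $z_*=(\Psi(\xi_*),0)$.

Suppose $F^j(O)$ and $F^{j'}(O)$ lie in one Fatou component, with $j<j'$. On these open sets the subsequence converges to $F^j(z_*)$ and $F^{j'}(z_*)$ respectively. By the identity theorem the two points are equal. This is impossible, because the orbit of $z_*$ tends to $p_1$ without reaching it. ∎

### Proof of Theorem B(1)

Here $a=N$ and $b=-a^{-2}$. A common zero of the three coordinates on the triangle would force $ab=1$. There is none off the triangle for large $N$, because the three cyclic permutations of $P/N$ tend to $z^2,x^2,y^2$. So the map is holomorphic. With $n_k=2^k+1$, condition (4) holds with $\lambda=-1/a$.

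Put $r_j=x_j/(1-x_j)$. Then
$$r_{j+1}=\frac{r_j(r_j^2+a)}{1+br_j^2},\qquad m(x_j)=M(r_j)\frac{1+r_j}{1+r_{j+1}},\qquad M(r)=\frac{ar^2-r/5+b}{1+br^2}.$$
Consequently
$$\beta=\lim_{j\to\infty}\frac{b^{-j}}{r_j},\qquad \frac\gamma\beta=\prod_{j<0}\frac{M(r_j)}b\ \prod_{j\ge0}\frac{b\,M(r_j)}a. \tag{6}$$

Let $a\to\infty$, with $\xi$ in a small complex neighbourhood of $[-4,-3]$. The recursion gives $r_j\sim a^j\xi$ uniformly for $j\le1$. It then gives $r_2\sim a^3\xi^3/(1-\xi^2)$, and $r_{j+1}=b^{-1}r_j\,(1+O(a^2/r_j^2))$ for $j\ge2$. Hence $\beta\sim a(1-\xi^2)/\xi^3$.

The factors in (6) with $j=-2,-1,0,1$ are asymptotic to
$$1+\frac\xi5,\qquad -a\xi\Big(\xi-\frac15\Big),\qquad -\frac{\xi^2}{a^2},\qquad -\frac{\xi^2}{1-\xi^2}.$$
The product of all the other factors tends to $1$. Therefore $\xi\in\mathcal U$ for large $a$, and $\mathcal L$ converges locally uniformly to
$$\mathcal L_\infty(\xi,\eta)=\Big(\xi^2\big(1+\tfrac\xi5\big)\big(\tfrac15-\xi\big)\,\eta,\ \ \frac{\xi^2-1}{\xi^3}\Big).$$

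With $\xi=-t$, the fixed point equation is
$$(1-t^{-2})(1-t/5)(t+1/5)=1.$$
The left side equals $256/225$ at $t=3$ and $63/80$ at $t=4$, so there is a solution $t\in(3,4)$. At this fixed point the derivative has
$$\det=1-\frac2{t^2-1}\in\Big(\frac34,1\Big),\qquad \operatorname{tr}=2-\frac t{5-t}+\frac t{t+1/5}\in\Big(-\frac32,\frac32\Big).$$
Since $|\operatorname{tr}|<1+\det<2$, both eigenvalues lie in the open unit disc. The attracting fixed point persists for large $N$, and Proposition 3 applies. ∎

### Proof of Theorem B(2)

Start from the square family with $a=2$ and $b=-1/4$. With $n_k=2^k$, condition (4) holds with $\lambda=1$.

The map $g(x)=2x-\frac34x^2-\frac14x^3$ has a critical point $c\in(0.9,1)$. On $(0,c]$ it is increasing and $g(x)>x$. So $c=\Psi(\xi_0)$ for some $\xi_0>0$ with $\Psi'(\xi_0)\ne0$, with backward orbit in $(0,c)$. Also $|g'|<0.6$ on $[0.9,1.1]$, and $g$ is injective on $[c,1.1]$. So the forward orbit of $c$ tends to $1$ without reaching it. Since $g'(c)=0$, we have $\beta'(\xi_0)=0$.

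We now keep $g$ and change $m$. Take any real $C^1$ function $m$ with $m(0)=b$ and $m(1)=a$ that does not vanish on this orbit. Formula (1) defines a $C^1$ function $\gamma$ of real $\xi$ near $\xi_0$, which depends continuously on $m$ in the $C^1$ topology.

The point $c$ is isolated in the orbit. By changing $m$ near $c$ we can therefore arrange
$$\gamma(\xi_0)=\xi_0/\beta(\xi_0),\qquad \gamma'(\xi_0)=0.$$
Then $(\xi_0,\beta(\xi_0))$ is a fixed point of $\mathcal L$ with nilpotent derivative. An attracting fixed point persists when we replace $m$ by a $C^1$-close polynomial
$$ax+b(1-x)+x(1-x)Q(1-x),\qquad Q\in\mathbb Q[x].$$

To realize this multiplier, add to $\ell$ the polynomial
$$y(1-y)\big[(1-x)Q(y)-xQ(1-y)\big]+xy(1-x)(1-y)\big[c_1(2x-1)+c_2(2y-1)\big]+c_3\,x(1-x)(2x-1)^{2n+1}.$$
The identity $\ell(1-x,1-y)=-\ell(x,y)$ still holds, so the new map $F$ commutes with $\sigma$. The first term produces the required $m$. The second changes neither $g$ nor $m$. The third changes $g$, but not $a$, $b$ or $m$.

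Fix $n$ large, and then take $c_3\ne0$ small and rational. The attracting fixed point persists. The top-degree part of $F$ is a nonzero multiple of $(x^{2n+5},y^{2n+5})$, so $F$ extends holomorphically to $\mathbb P^2$. Proposition 3 applies.

Finally choose $c_1,c_2\in\mathbb Q$ so that the derivative of $F$ vanishes at the fixed point $(\frac12,\frac12)$, and move that point to the origin. For a suitable integer $N$, the conjugate $z\mapsto N^{-1}F(Nz)$ has integer coefficients. ∎

## 4. The return map near the identity

From now on $F$ is $T_{a,b}$ or $S_{a,b}$. Direct computation gives
$$g(x)=x+\frac{x(1-x)\big((a-1)(1-x)+(1-b)x\big)}{1+\kappa(a+b-2)x(1-x)},\qquad m(x)=\frac{ax+b(1-x)}{1+\kappa(a+b-2)x(1-x)}. \tag{7}$$

### Parameters

Let $\alpha=(1+\sqrt5)/2$. For $|\rho|<1$, $\operatorname{Im}\rho<0$ and a large integer $N$, put
$$u=\frac{2\pi i}{\alpha-\rho},\qquad \varepsilon=\alpha^{-N},\qquad a=e^{\varepsilon u},\qquad b=e^{-\varepsilon\rho u}.$$
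Then $\operatorname{Re}u>0$ and $\operatorname{Re}(\rho u)=\alpha\operatorname{Re}u$. Hence $|a|>1$ and $|ab|<1$.

Let $n_k=\alpha^k+(-\alpha)^{-k}$ be the Lucas numbers, which are integers. For fixed $N$,
$$\varepsilon u\,(n_{k+1}-\rho n_k)=2\pi i\,\alpha^{k-N}+O(\alpha^{-k})=2\pi i\,n_{k-N}+O(\alpha^{-k}).$$
Thus (4) holds with
$$\lambda=1,\qquad \lambda_k-1=O(\alpha^{-k}). \tag{8}$$

Take the branch of $\log\rho$ with imaginary part in $(\pi,2\pi)$, and define the nonconstant holomorphic function
$$s_0(\rho)=\frac{(2+\kappa)\log\rho}{u\,(1-\rho)}.$$
At $\rho=-ir$, its imaginary part is a negative multiple of
$$(\alpha+r^2)\log r+\tfrac{3\pi}2(\alpha-1)r,$$
which changes sign on $(0,1)$. Fix $\rho_0=-ir_0$, with $0<r_0<1$, such that **$s_0(\rho_0)$ is real**. In this section and the next, $\rho$ ranges over a small disc about $\rho_0$, and all estimates are uniform in $\rho$.

For small $\varepsilon$, both maps are holomorphic on $\mathbb P^2$.

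- For $T_{a,b}$ the conditions are $ab\ne1$ and $1+b\zeta+a\zeta^2\neq0$ whenever $\zeta^3=1$. For $\zeta\ne1$, the last expression is $\varepsilon u\zeta(\zeta-\rho)+O(\varepsilon^2)$.
- For $S_{a,b}$ the conditions are $a+b\ne2$ and $(a-1)^2+(1-b)^2\ne0$. They hold because $\rho\ne1,\pm i$.

### The limiting flow

By (7), locally uniformly on $\mathbb C$,
$$g(x)=x+\varepsilon V(x)+O(\varepsilon^2),\qquad \log m(x)=\varepsilon\Lambda(x)+O(\varepsilon^2),$$
where
$$V(x)=u\,x(1-x)\big(1-(1-\rho)x\big),\qquad \Lambda(x)=u\big(x-\rho(1-x)-\kappa(1-\rho)x(1-x)\big).$$
Linearizing $V$ at $0$ gives a solution $x(\tau)$ of $x'=V(x)$ with $x(\tau)\sim e^{u\tau}$ as $\operatorname{Re}\tau\to-\infty$ in horizontal strips.

**Lemma 4.** *There is a strip $\Sigma=\{|\operatorname{Im}(\tau-\tau_0)|\le2d\}$, with $d>0$, such that for all $\rho$ near $\rho_0$ the solution is holomorphic on $\Sigma$, tends to $1$ as $\operatorname{Re}\tau\to+\infty$, and satisfies $|x(1-x)|\le Ce^{-c|\operatorname{Re}\tau|}$ for some $C,c>0$.*

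*Proof.* For the real-time flow, $0$ is a source and $1$ is a sink. The third zero of $V$ is also a source, since there
$$\operatorname{Re}\frac1{V'}=\operatorname{Re}\Big(\frac1{\rho u}-\frac1u\Big)=\frac{\operatorname{Re}u}{|u|^2}\Big(\frac\alpha{|\rho|^2}-1\Big)>0.$$
Take $\rho=\rho_0$ and remove small discs about the three zeros. The flow preserves the area form with density $|V|^{-2}$, and the remaining region has finite area.

Only two trajectories reach infinity in positive time, because $\int_\infty^x dx/V\sim \mathrm{const}\cdot x^{-2}$. The other trajectories leaving the disc about $0$ exist for all positive time and never enter a source disc afterwards. They sweep out infinite area, so one of them enters the disc about $1$.

This trajectory is $x(\tau)$ on some horizontal line. Continuous dependence and exponential convergence at both ends give the statement for nearby lines and nearby $\rho$. ∎

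Let $l_0,l_1,l_2$ be the logarithms of $x$, $1-x$ and $1-(1-\rho)x$ on $\Sigma$ for which $l_0-u\tau$, $l_1$ and $l_2$ tend to $0$ at the left end. Put
$$H=-\rho\, l_0-\rho^{-1}l_1+(\rho+\rho^{-1}+\kappa)\,l_2.$$
Differentiation shows that
$$H'(\tau)=\Lambda(x(\tau)),\qquad u\tau=l_0-\rho^{-1}l_1+(\rho^{-1}-1)\,l_2.$$
At the left end, $H+\rho u\tau\to0$. At the right end, the functions
$$l_1+\rho u\tau=\rho\, l_0+(1-\rho)\,l_2,\qquad H-u\tau=-(1+\rho)\,l_0+(1+\rho+\kappa)\,l_2$$
converge. Denote the exponentials of their limits by $\beta_*$ and $\gamma_*$; these are holomorphic in $\rho$. Since $e^{l_0}\to1$ and $e^{l_2}\to\rho$, adding the two expressions gives
$$\beta_*\gamma_*=\rho^{2+\kappa}. \tag{9}$$

**Proposition 5.** *For small $\varepsilon$ and $|\operatorname{Im}(\tau-\tau_0)|\le d$, we have $e^{u\tau}\in\mathcal U$ and, uniformly,*
$$\beta(e^{u\tau})=\beta_*e^{-\rho u\tau}(1+O(\varepsilon)),\qquad \gamma(e^{u\tau})=\gamma_*e^{(1+\rho)u\tau}(1+O(\varepsilon)).$$

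*Proof.* Let $\phi^s$ be the flow of $V$, and work on a fixed disc containing $\overline{x(\Sigma)}$. The maps $g$ and $\phi^\varepsilon$ fix $0$ and $1$ with the same multipliers. Also $\log m=\varepsilon\Lambda$ at $0$ and at $1$. Hence
$$g-\phi^\varepsilon=O\big(\varepsilon^2x^2(1-x)^2\big),\qquad \log m-\int_0^\varepsilon\Lambda\circ\phi^s\,ds=O\big(\varepsilon^2x(1-x)\big).$$
Near $\overline{x(\Sigma)}$, the function $|V|$ is comparable to $|x(1-x)|$. Integrating $dx/V$ from $\phi^\varepsilon(x)$ to $g(x)$, we obtain $g(x(\tau))=x(\hat g(\tau))$ on a slightly smaller strip, where
$$\hat g(\tau)=\tau+\varepsilon+O\big(\varepsilon^2e^{-c|\operatorname{Re}\tau|}\big).$$
Since $H'$ is bounded, we also have
$$\log m(x(\tau))=H(\hat g(\tau))-H(\tau)+O\big(\varepsilon^2e^{-c|\operatorname{Re}\tau|}\big).$$
Each application of $\hat g$ increases $\operatorname{Re}\tau$ by at least $\varepsilon/2$. So along an orbit both errors sum to $O(\varepsilon)$. In particular, orbits starting with $|\operatorname{Im}(\tau-\tau_0)|\le d$ stay in the strip.

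Let $\tau_j=\lim_n\hat g^{\,n+j}(\tau-n\varepsilon)$, along a diagonal subsequence. Since $a^nx(\tau-n\varepsilon)\to e^{u\tau}$, we have $x(\tau_j)=x_j(e^{u\tau})$. Thus $e^{u\tau}\in\mathcal U$.

The differences $\tau_j-\tau-j\varepsilon$ are $O(\varepsilon)$, and $1-x(\tau_j)\sim\beta_*e^{-\rho u\tau_j}$ as $j\to+\infty$. This gives the formula for $\beta$. Finally, by telescoping,
$$\sum_{j=-n}^{n-1}\log m(x_j)-n\varepsilon u(1-\rho)=H(\tau_n)-H(\tau_{-n})-n\varepsilon u(1-\rho)+O(\varepsilon).$$
Exponentiate and let $n\to\infty$. The asymptotics of $H$ at the two ends give the formula for $\gamma$. ∎

### A normal form

Put $\tau=\tau_0+\varepsilon t$. Write the two error factors in Proposition 5 as $e^{\varepsilon u\hat\beta(t)}$ and $e^{\varepsilon u\hat\gamma(t)}$. The functions $\hat\beta,\hat\gamma$ are holomorphic in $(t,\rho)$ and uniformly bounded for $|\operatorname{Im}t|<d/\varepsilon$. By (2) they are $1$-periodic.

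Let $\hat\beta_0,\hat\gamma_0$ be their means. Their $n$-th Fourier coefficients are $O(e^{-2\pi|n|d/\varepsilon})$. Hence
$$\varphi=\hat\gamma-\hat\gamma_0,\qquad \psi=\hat\beta-\hat\beta_0+\rho\varphi$$
tend to zero uniformly on $|\operatorname{Im}t|\le4$ as $\varepsilon\to0$. Define
$$s=\frac{s_0(\rho)}\varepsilon+\frac{\hat\beta_0+\hat\gamma_0}{1-\rho},\qquad \Pi(t,w)=\Big(e^{u\tau},\ \gamma_*^{-1}e^{-\rho u\tau+\varepsilon u(w+s-\hat\gamma_0)}\Big). \tag{10}$$
Substitution, using (9), gives $D\circ\Pi(t,w)=\Pi(t+1,w)$ and
$$\mathcal L\circ\Pi=\Pi\circ G,\qquad G(t,w)=\big(t+s+w+\varphi(t),\ \rho w+\psi(t)\big). \tag{11}$$

## 5. An attracting invariant strip

**Lemma 6.** *Let $\rho$ vary in a disc on which $|\rho|\le\rho_1<1$. Let $\varphi,\psi$ be holomorphic in $(t,\rho)$, $1$-periodic in $t$, and bounded by a sufficiently small $e_0$ on $|\operatorname{Im}t|\le4$. Then there are $\mu$ and $1$-periodic holomorphic functions $P,Q$ on $|\operatorname{Im}\theta|<1$, all holomorphic in $\rho$, such that*
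$$\begin{aligned}P(\theta+\alpha)&=P(\theta)+\mu+Q(\theta)+\varphi(\theta+P(\theta)),\\ Q(\theta+\alpha)&=\rho\, Q(\theta)+\psi(\theta+P(\theta)).\end{aligned}$$
*Moreover $\mu,P,Q,P',Q'$ are $O(e_0)$.*

*Proof.* We use Newton's method, starting from $P=Q=\mu=0$. A superscript $+$ denotes translation of $\theta$ by $\alpha$.

Consider an approximate solution on $|\operatorname{Im}\theta|<r\le2$, with $P,Q,P',Q'$ small. Let $E_1,E_2$ be the right sides minus the left sides, and suppose both are bounded by $E$. Make the correction
$$P\mapsto P+(1+P')Z_1,\qquad Q\mapsto Q+Q'Z_1+Z_2,\qquad\mu\mapsto\mu+\zeta.$$
Put $p=1+(P')^+$ and $\vartheta=(Q')^+/p$. By Taylor's formula, the new errors are
$$E_1+\zeta+Z_2+p\,(Z_1-Z_1^+)+E_1'Z_1+O(Z_1^2),$$
$$E_2+\rho Z_2-Z_2^++\vartheta p\,(Z_1-Z_1^+)+E_2'Z_1+O(Z_1^2).$$
Only the last two terms of each remain if we solve
$$Z_2^+-(\rho-\vartheta)Z_2=E_2-\vartheta(E_1+\zeta),\qquad Z_1^+-Z_1=(E_1+Z_2+\zeta)/p. \tag{12}$$

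Since $\sup|\rho-\vartheta|\le(1+\rho_1)/2<1$, a Neumann series solves the first equation on the same strip. The solution has the form $Z_2=Z_{20}+\zeta Z_{21}$, where $Z_{20}=O(E)$ and $Z_{21}$ is small. The mean of $(1+Z_{21})/p$ is close to $1$. So there is a unique $\zeta=O(E)$ for which the right side of the second equation has mean zero.

The golden mean satisfies $|e^{2\pi in\alpha}-1|\ge c/|n|$ for $n\neq0$. Fourier series therefore give a mean-zero solution $Z_1=O(\varrho^{-2}E)$ on the strip of half-width $r-\varrho$. On the strip of half-width $r-2\varrho$, Cauchy's estimates show that the corrections and their derivatives are $O(\varrho^{-3}E)$. The new errors there are $O(\varrho^{-4}E^2)$.

At step $j$ take $r=1+2^{-j}$ and $\varrho=2^{-j-2}$. The error bounds satisfy $e_{j+1}\le C\,16^je_j^2$. If $16Ce_0\le1$, induction gives $e_j\le16^{-j}e_0$. The corrections and their derivatives are then $O(2^{-j}e_0)$. For small $e_0$ this preserves the smallness assumptions and gives convergence. Every step is holomorphic in $\rho$. ∎

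Apply the lemma to (11), and let $j_\varepsilon=\lfloor s_0(\rho_0)/\varepsilon\rfloor$. By (10), as $\varepsilon\to0$,
$$\varepsilon\,(s-\mu-\alpha-j_\varepsilon)\longrightarrow s_0(\rho)-s_0(\rho_0)$$
uniformly near $\rho_0$. By Hurwitz's theorem, for every large $N$ there is $\rho$ near $\rho_0$ such that
$$\omega:=s-\mu=\alpha+j_\varepsilon\in\mathbb R.$$
These are the parameters of Theorem A. They tend to $(a,b)=(1,1)$ as $N\to\infty$. For them, Lemma 6 gives
$$G\big(\theta+P(\theta),\ Q(\theta)+v\big)=\big(\theta+\omega+P(\theta+\omega)+v,\ \ Q(\theta+\omega)+\rho v\big). \tag{13}$$

## 6. Proof of Theorem A

Fix such a parameter, with $N$ so large that $|P|,|P'|\le\frac12$ and $\rho_2:=|\rho|+2\sup|Q'|<1$. Constants may now depend on $N$.

### An open subset of the Fatou set

Put $v_*=(1-\rho_2)/10$ and
$$\mathcal B=\{|\operatorname{Re}\theta|\le4,\ |\operatorname{Im}\theta|\le\tfrac12,\ |v|\le v_*\},\qquad W=\{|\operatorname{Re}\theta|<2,\ |\operatorname{Im}\theta|<\tfrac14,\ |v|<\tfrac12v_*\}.$$
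For a large multiple $k_0$ of $q$, let $c_k$ be the fractional part of $(k-k_0)\omega$. The integers $l_k=c_{k+1}-c_k-\omega$ take only two values, which do not depend on $k_0$. Define
$$\Pi_1(\theta,v)=D^{-R}\,\Pi\big(\theta+P(\theta),\ Q(\theta)+v\big).$$
Here the integer $R$ is chosen so large that Proposition 2 applies to $K=\Pi_1(\mathcal B)$ for both values of $l$.

The coordinates $(t,w)$ are affine functions of $(\log\xi,\log\eta)$. By (5), (8) and (11), the map $R_{k,l_k}$ therefore lifts to $G+(l_k,0)+O(\alpha^{-k})$. By (13), in the coordinates $(\theta,v)$ this lift is a holomorphic map $(\theta,v)\mapsto(\tilde\theta,\tilde v)$ on $\mathcal B$ with
$$|(\tilde\theta-c_{k+1})-(\theta-c_k)|\le2|v|+C\alpha^{-k},\qquad |\tilde v|\le\rho_2|v|+C\alpha^{-k}. \tag{14}$$

Start from $(\theta_{k_0},v_{k_0})\in W$ and apply these maps successively. While the orbit stays in $\mathcal B$, (14) bounds the total variation of $\theta_k-c_k$ by $\frac1{10}+O(\alpha^{-k_0})$. This is less than $\frac14$ for large $k_0$. By induction, the orbit stays in $\mathcal B$ forever. Moreover, uniformly on $W$,
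$$v_k\to0,\qquad\theta_k-c_k\to\Theta, \tag{15}$$
where $\Theta$ is holomorphic and $|\Theta-\theta_{k_0}|\le\frac14$. In particular, $\Theta$ is not constant.

By the normality remark in §2, the connected open set $O=\chi_{n_{k_0}}\Pi_1(W)$ lies in a Fatou component $\Omega$.

### Invariance

We have $D\,\Pi_1(0,0)=\Pi_1(1,0)$, and both $(0,0)$ and $(1,0)$ lie in $W$. By Lemma 1, as $n\to\infty$,
$$F\big(\chi_{n}\Pi_1(0,0)\big)=\chi_n\big(\Pi_1(1,0)+o(1)\big).$$
The set $\Pi_1(W)$ is open and independent of $k_0$. So $F(O)\cap O\ne\emptyset$ for large $k_0$, and $\Omega$ is invariant.

### The limit maps

Put $N_k=\sum_{k_0\le j<k}(n_j+l_j)$. By (5), on $O$ we have
$$F^{N_k}=\sigma^k\chi_{n_k}\Pi_1(\theta_k,v_k).$$
Let $h$ be a limit of $F^n$ along some sequence of times. After passing to a subsequence, we are in one of two cases.

*Case 1: $N_{k-1}<n<N_k$, both distances tend to infinity, and $k\equiv\nu\pmod q$.* By (3), $h=p_\nu$ on $O$, and hence on $\Omega$.

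*Case 2: $n=N_k+j$ with $j\in\mathbb Z$ fixed, $k\equiv\nu\pmod q$, and $c_k\to c$.* By Proposition 2 and (15), on $O$ we have
$$h=\sigma^\nu\big(\Psi(a^j\xi),0\big),$$
where $\xi\in\mathcal U$ is the first coordinate of $\Pi_1(\Theta+c,0)$. Since $\Theta$ is not constant, neither is $h$. By the identity theorem $h(\Omega)\subset L_\nu$, so $h$ has rank one.

Both cases occur for every $\nu$. This proves assertion 1 and the first sentence of assertion 2.

### The limit sets

Every orbit in $\Omega$ accumulates at every vertex. Each line $L_\nu$ is invariant and misses some vertex, so $\Omega$ meets none of the lines. All limit sets lie in these lines, so $\Omega$ is non-recurrent.

Let $h:\Omega\to L_\nu$ be a nonconstant limit map. The maps $F^n\circ h$ are limit maps, so they form an equicontinuous family. Since $h$ is open as a map to $L_\nu$, the domain $h(\Omega)$ lies in the Fatou set of the rational map $F|_{L_\nu}$. That map has degree at least two, so $h(\Omega)$ is hyperbolic.

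By Case 2, the connected set $h(\Omega)$ meets the basin of $p_{\nu+1}$ for $F|_{L_\nu}$. It therefore lies in that basin. The sets $F^n(\Omega)$ avoid $L_{\nu+1}$, so Hurwitz's theorem shows that $h(\Omega)$ omits $p_{\nu+1}$. Thus $h(\Omega)$ contains no fixed point of $F$. Two distinct invariant lines meet at a fixed point, so $h(\Omega)$ meets none of the other lines. This completes assertion 2.

### The averages

Fix $z\in\Omega$ and neighbourhoods of the vertices. By Case 1, between times $N_{k-1}$ and $N_k$ the orbit of $z$ spends all but boundedly many steps in the neighbourhood of $p_k$. Since $N_k-N_{k-1}\sim\alpha^{k-1}$, along $k\equiv\nu\pmod q$ we get
$$\frac1{N_k}\sum_{n<N_k}\delta_{F^n(z)}\longrightarrow\frac{1-\alpha^{-1}}{1-\alpha^{-q}}\ \sum_{j=0}^{q-1}\alpha^{-j}\,\delta_{p_{\nu-j}}.$$
These $q$ limits are distinct. This proves assertion 3 and Theorem A. ∎

## References

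- **[AB]** M. Astorg, L. Boc Thaler, *Dynamics of skew-products tangent to the identity*, arXiv:2204.02644.
- **[ABDPR]** M. Astorg, X. Buff, R. Dujardin, H. Peters, J. Raissy, *A two-dimensional polynomial mapping with a wandering Fatou component*, Ann. of Math. 184 (2016).
- **[ABP]** M. Astorg, L. Boc Thaler, H. Peters, *Wandering domains arising from Lavaurs maps with Siegel disks*, Anal. PDE 16 (2023).
- **[B]** L. Boc Thaler, *On the rank-one limit sets for maps in the constant-Jacobian shear group of $\mathbb C^2$*, arXiv:2610.17335.
- **[BB]** P. Berger, S. Biebler, *Emergence of wandering stable components*, J. Amer. Math. Soc. 36 (2023).
- **[BBS]** V. Beltrami, A. M. Benini, A. Saracco, *Escaping Fatou components with disjoint hyperbolic limit sets*, arXiv:2308.05529.
- **[Be]** V. Beltrami, *Automorphisms of $\mathbb C^2$ with cycles of escaping Fatou components with hyperbolic limit sets*, arXiv:2401.16903.
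- **[BFP]** L. Boc Thaler, J. E. Fornæss, H. Peters, *Fatou components with punctured limit sets*, arXiv:1308.3407.
- **[CCL]** R. Calleja, A. Celletti, R. de la Llave, *A KAM theory for conformally symplectic systems: efficient algorithms and their validation*, J. Differential Equations 255 (2013).
- **[D]** R. Dujardin, *Geometric methods in holomorphic dynamics*, arXiv:2109.04185.
- **[FS]** J. E. Fornæss, N. Sibony, *Classification of recurrent domains for some holomorphic maps*, Math. Ann. 301 (1995).
- **[LP]** M. Lyubich, H. Peters, *Classification of invariant Fatou components for dissipative Hénon maps*, Geom. Funct. Anal. 24 (2014).
- **[T]** F. Takens, *Heteroclinic attractors: time averages and moduli of topological conjugacy*, Bol. Soc. Brasil. Mat. 25 (1994).
- **[U]** T. Ueda, *Holomorphic maps on projective spaces and continuations of Fatou maps*, Michigan Math. J. 56 (2008).
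- **[Z]** M. I. Zakharevich, *On the behaviour of trajectories and the ergodic hypothesis for quadratic mappings of a simplex*, Russian Math. Surveys 33 (1978).
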